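\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tay}{Tay}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\scl}{sc}
\DeclareMathOperator{\re}{Re}

\title{Critical correlation functions of all local fields in the\\
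$4$-dimensional $n$-component $|\varphi|^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-distance behaviour of the critical correlation functions of arbitrary local polynomials in the field, at any number of points, for the weakly coupled $n$-component $|\vp|^4$ model on $\Z^4$ with $n\ge1$. Every such polynomial decomposes into scaling fields, whose correlations are those of Wick polynomials of the free field multiplied by powers of a logarithm. The powers are the eigenvalues of an explicit operator. In particular, for $n\ge2$ the two-point function of a harmonic polynomial of degree $l$ decays as $|x|^{-2l}(\log|x|)^{-2l(l-1)/(n+8)}$, and for all $n$ we find the decay of the correlation of the $p$-th powers of field components for every $p$. Slade and Tomberg had treated two points and degree at most two. Our smallness condition on the coupling constant is independent of the degrees and of the number of points.
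\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A lattice spin system at its critical point is expected to be described at long distances by a continuum field theory, and the description should cover more than the spin itself. Every function of finitely many spins ought to decompose into \emph{scaling fields}, each with its own exponent. In two dimensions this correspondence has been studied for solvable models \cite{HKV}, and it has been established in full for the discrete Gaussian free field \cite{ABK}.

Our subject is the $n$-component $|\vp|^4$ model in its upper critical dimension $d=4$. Here the continuum theory is free, but the interaction dies out so slowly that it leaves a power of a logarithm on the scaling fields. Logarithmic corrections were predicted in \cite{LK,BGZ,WR}. For general composite fields, the predicted powers come from the first-order anomalous dimensions computed by Wegner \cite{Weg} and by Kehrein, Wegner and Pismak \cite{KWP,KW}.

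The rigorous results concern fields of low degree. For $n=1$ and weak coupling, Gaussian decay of the critical two-point function was proved in \cite{GK85,FMRS}, the correlation of $\vp_0^2$ with $\vp_x^2$ was found in \cite{GK86}, and corrections near the critical point were obtained in \cite{HT}. Gaussianity of the scaling limit of the field is known for $n=1$ without weak coupling \cite{AD}. For general $n$, Bauerschmidt, Brydges and Slade \cite{BBS} constructed the critical renormalisation group flow. Building on this, Slade and Tomberg \cite{ST} determined the decay of $\la(\vp_0^i)^p;(\vp_x^j)^p\ra$ for $p=1,2$, and left the case $p>2$ open. Subsequent work has dealt with the correlation length of finite order \cite{BSTW} and with finite-size scaling on the torus \cite{Park}.

In this paper we remove the restrictions on the degree and on the number of points, and we allow arbitrary lattice derivatives.

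\subsection{The $|\vp|^4$ model}

Let $\Lambda=\Lambda_N=\Z^4/L^N\Z^4$, where $L$ is a large integer. For $\vp:\Lambda\to\R^n$, set
\[
v(\vp_x)=\tfrac14|\vp_x|^4,\qquad \tau_x=\tfrac12|\vp_x|^2,\qquad
\tau_{\Delta,x}=\tfrac12\vp_x\cdot(-\Delta\vp)_x ,
\]
with $\Delta$ the lattice Laplacian. We write $\la\cdot\ra_{g,\nu,N}$ for the probability measure proportional to
$\exp\bigl(-\sum_x(gv(\vp_x)+\nu\tau_x+\tau_{\Delta,x})\bigr)d\vp$.
For small $g>0$, let $\nu_c=\nu_c(g,n)$ be the critical value of \cite{BBS}, at which the susceptibility diverges.

Let $\cO$ be the algebra of \emph{local polynomials}, meaning complex polynomials in finitely many of the variables $\vp_x^i$, $x\in\Z^4$. The translate of $O\in\cO$ by $x$ is $O(x)$. As in \cite{ST}, critical expectations are defined by
\begin{equation}\label{e:lim}
\la O\ra=\lim_{\nu\downarrow\nu_c}\lim_{N\to\infty}\la O\ra_{g,\nu,N},
\end{equation}
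and $\la O;O'\ra=\la OO'\ra-\la O\ra\la O'\ra$.

\subsection{The free field and the operator $\Gamma$}

Let $\cP$ be the algebra of complex polynomials in symbols $\partial^\alpha\vp^i$, where $\alpha$ is a multi-index. The symbol $\partial^\alpha\vp^i$ has \emph{dimension} $1+|\alpha|$. We write $\cP_d$ for the part of dimension $d$, and $\cP_{\le D}=\bigoplus_{d\le D}\cP_d$.

Let $G(x)=(4\pi^2|x|^2)^{-1}$. Given distinct points $x_1,\dots,x_k$, let $\GG(P_1,\dots,P_k)$ be the correlation of the Wick polynomials $:\!P_i\!:\!(x_i)$ of the massless free field on $\R^4$. It is the sum over all pairings of the factors in which no $P_i$ is paired with itself, where $\partial^\alpha\vp^i$ at $x$ and $\partial^\beta\vp^j$ at $y$ contribute $\delta_{ij}\partial_x^\alpha\partial_y^\beta G(x-y)$. It vanishes if some $P_i$ lies in the ideal $\cI$ generated by the $\partial^\alpha\Delta\vp^i$.

The contractions of $P$ with a single vertex at $x\ne0$ add up to
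\begin{equation}\label{e:star}
P\star_G v_x=\sum_{k=1}^4\frac1{k!}\sum_{\substack{\alpha_1,\dots,\alpha_k\\ i_1,\dots,i_k}}
\frac{\partial^kP}{\partial(\partial^{\alpha_1}\vp^{i_1})\cdots\partial(\partial^{\alpha_k}\vp^{i_k})}
\prod_{l=1}^k(\partial^{\alpha_l}G)(-x)\;(\partial_{i_1}\!\cdots\partial_{i_k}v)(\vp(x)),
\end{equation}
where $\vp(x)$ is the formal series $\sum_\alpha x^\alpha\partial^\alpha\vp/\alpha!$. We define $\Gamma:\cP_d\to\cP_d$ by
\begin{equation}\label{e:Gamma}
\Gamma P=\frac1\beta\int_{|x|=1}(P\star_Gv_x)_d\;dx,\qquad \beta=\frac{n+8}{8\pi^2}.
\end{equation}
The subscript $d$ selects the part of dimension $d$, and $dx$ is surface measure. This is a position-space form of the first-order mixing operator studied in \cite{KWP,KW}. It commutes with $O(n)$, and it preserves $\cI$ because $G$ is harmonic.

Suppose that $P=|\vp|^{2q}H(\vp)$, with $H$ a homogeneous harmonic polynomial of degree $l$ on $\R^n$, and put $p=2q+l$. The terms $k=1,4$ do not contribute to $\Gamma P$, and the term $k=3$ lies in $\cI$ by rotation invariance. The term $k=2$ gives $(n+8)^{-1}\bigl(\frac12|\vp|^2\Delta_{\R^n}P+p(p-1)P\bigr)$. Therefore
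\begin{equation}\label{e:gamma}
\Gamma P\equiv\gamma_{q,l}P\pmod{\cI},\qquad
\gamma_{q,l}=\frac{l(l-1)+q(n+6q+6l-4)}{n+8}.
\end{equation}

\subsection{Main results}

In all our results, $L$ is sufficiently large depending on $n$, and $g$ is sufficiently small depending only on $n$ and $L$. We fix $k\ge2$ and $\kappa>1$, and consider points of $\Z^4$ with
\[
R/\kappa\le|x_i-x_j|\le R\quad(1\le i<j\le k),\qquad R\to\infty .
\]
Errors are expressed in terms of $\cE_R=(\log\log R)^c/\log R$. The exponent $c$ and all implied constants may depend on everything except $R$ and the points.

\begin{theorem}\label{t:main}
Let $n\ge1$. The limit \eqref{e:lim} exists for every $O\in\cO$. For every $D\ge0$ there are linear maps $P\mapsto[P]$ from $\cP_{\le D}$ to $\cO$ and $\scl:\cO\to\cP_{\le D}$, both commuting with $O(n)$, with the following properties.

\smallskip\noindent(i) $[1]=1$, $\scl[P]=P$, and $\la O\ra$ is the constant term of $\scl O$.

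\smallskip\noindent(ii) If $P_i\in\cP_{d_i}$ with $d_i\le D$, then
\begin{equation}\label{e:main}
\Bigl\la\prod_{i=1}^k\bigl[(\log R)^\Gamma P_i\bigr](x_i)\Bigr\ra
=\GG(P_1,\dots,P_k)+O\bigl(R^{-\sum_id_i}\cE_R\bigr).
\end{equation}

\noindent(iii) If one or more factors on the left of \eqref{e:main} are replaced by $O_i(x_i)$ with $\scl O_i=0$, then the expectation is $O(R^{-\sum_id_i})$, where $d_i=D+\frac12$ for the replaced factors.
\end{theorem}

Part (ii) realises every local field of the free theory on the lattice. Part (iii) says that there are no others: any $O\in\cO$ equals $[\scl O]$ up to a field of dimension larger than $D$. All the exponents in \eqref{e:gamma} therefore occur.

\begin{cor}\label{c:weg}
Let $n\ge1$. For each $P=|\vp|^{2q}H(\vp)$ as in \eqref{e:gamma} there is $\Phi_P\in\cO$ such that
\[
\Bigl\la\prod_{i=1}^k\Phi_{P_i}(x_i)\Bigr\ra
=(\log R)^{-\sum_i\gamma_{q_i,l_i}}\Bigl(\GG(P_1,\dots,P_k)+O\bigl(R^{-\sum_i(2q_i+l_i)}\cE_R\bigr)\Bigr).
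\]
\end{cor}

The next theorem concerns polynomials in a single spin, with no counterterms. It includes the assertion that the amplitudes never vanish, however large the degree is in relation to $1/g$.

\begin{theorem}\label{t:bare}
(i) Let $n\ge2$. There are constants $A_l>0$ such that, for homogeneous harmonic polynomials $H_i$ of degrees $l_i\ge1$,
\begin{equation}\label{e:harm}
\Bigl\la\prod_{i=1}^kH_i(\vp_{x_i})\Bigr\ra
=\prod_{i=1}^k\frac{A_{l_i}}{(\log R)^{l_i(l_i-1)/(n+8)}}\;
\Bigl(\GG(H_1,\dots,H_k)+O\bigl(R^{-\sum_il_i}\cE_R\bigr)\Bigr).
\end{equation}
(ii) Let $n\ge1$ and $p\ge1$. There are constants $B_p>0$ such that, as $|x|\to\infty$,
\[
\la(\vp_0^i)^p;(\vp_x^j)^p\ra=B_p\times
\begin{cases}
(\delta_{ij}+o(1))\,|x|^{-2}&(p\text{ odd}),\\
(1+o(1))\,|x|^{-4}(\log|x|)^{-2/3}&(p\text{ even},\ n=1),\\
(\delta_{ij}-\frac1n+o(1))\,|x|^{-4}(\log|x|)^{-4/(n+8)}&(p\text{ even},\ n\ge2).
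\end{cases}
\]
\end{theorem}

The cases $k=2$, $l_i\le2$ of (i) and $p\le2$ of (ii) are contained in \cite[Theorem~1.2]{ST}, which also gives a slightly sharper error term and the behaviour of the amplitudes as $g\downarrow0$. We know of no earlier rigorous asymptotic formula for the critical correlations of local fields of higher degree. For $n=1$, the behaviour for odd $p$ is argued in the physics paper \cite{Kau}.

With $z=\vp^1+i\vp^2$, a special case of \eqref{e:harm} is
\[
\la z_0^{\,l}\,\bar z_x^{\,l}\ra\sim A_l^2\,l!\,(2G(x))^l(\log|x|)^{-2l(l-1)/(n+8)} .
\]
At $n=0$ this exponent is the one proved in \cite{ST} for watermelon networks of $l$ weakly self-avoiding walks. We do not treat $n=0$ here, and we do not remove the assumption of weak coupling.

The proof has three main features.
\begin{enumerate}
\item The only renormalisation group input is the flow without observables of \cite{BBS}, and we use it only near $\vp=0$. From it we build a second, simpler, polymer representation of the partition function, in which observables can be inserted and propagated. This uses the polymer and extraction formalism of \cite{BY,Bry}, with the large-field scale $g^{-1/4}$ as in \cite{GK85,BS5}.
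\item The polymer representation is needed only for crude bounds. Its role is to close the hierarchy of flow equations \cite{Pol} for the Taylor coefficients of an observable. The exponents then come from an asymptotic integration argument of Levinson type \cite{BL}.
\item Observables of high dimension require larger renormalisation steps and a smaller coupling. We begin such steps at a late scale, where the running coupling is already as small as we please. This is why $g$ does not depend on $D$.
\end{enumerate}

\section{Reformulation of the problem}

\subsection{Change of variables and progressive integration}

Given $m^2>0$ and $z_0>-1$, put
\begin{equation}\label{e:cov}
g_0=g(1+z_0)^2,\qquad\nu_0=(1+z_0)\nu-m^2 .
\end{equation}
For any coupling constants $g_j,\nu_j,z_j$, let $V_j(X)=\sum_{x\in X}(g_jv(\vp_x)+\nu_j\tau_x+z_j\tau_{\Delta,x})$, and let $Z_0=e^{-V_0(\Lambda)}$. After rescaling the field by $(1+z_0)^{1/2}$, we have $\la O\ra_{g,\nu,N}=\Ex(OZ_0)/\Ex Z_0$, where $\Ex$ is the Gaussian expectation with covariance $(-\Delta+m^2)^{-1}$. The rescaling multiplies each monomial by a positive constant, which converges as $\nu\downarrow\nu_c$, and we suppress it.

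We use the decomposition $(-\Delta_{\Z^4}+m^2)^{-1}=\sum_{j\ge1}C_j$ of \cite{Bau} and \cite[Proposition~6.1]{BBS3}. The $C_j$ are translation invariant, positive semi-definite, and continuous in small $m^2\ge0$. With $\nabla^\alpha$ denoting forward differences,
\begin{equation}\label{e:Cj}
C_j(x)=0\ \text{ if }|x|_\infty\ge\tfrac12L^j,\qquad
|\nabla^\alpha C_{j+1}(x)|\le c_\alpha L^{-(2+|\alpha|)j}\ \text{ for every }\alpha .
\end{equation}
On the torus, the terms with $j\ge N$ are replaced by one last covariance. It obeys the bound for $C_N$ when $m^2L^{2N}$ is bounded below. Let $w_j=C_1+\dots+C_j$, and let $(\Ex_C\theta F)(\vp)=\Ex F(\vp+\zeta)$ with $\zeta$ Gaussian of covariance $C$. We define
\begin{equation}\label{e:Zj}
Z_j=\Ex_{w_j}\theta Z_0,\qquad Z_j^O=\Ex_{w_j}\theta(OZ_0),\qquad O_j=Z_j^O/Z_j .
\end{equation}
Thus $\la O\ra_{g,\nu,N}=O_N|_{\vp=0}$. We write $O_j\{0\}$ for the value of $O_j$ at $\vp=0$.

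For $m=0$, let $\bar C_j=\sum_{i>j}C_i$. This agrees with the lattice Green function $\bar C_0$ for $|x|_\infty\ge\frac12L^j$, and
\begin{equation}\label{e:Green}
\nabla^\alpha\bar C_0(x)=\partial^\alpha G(x)+O(|x|^{-3-|\alpha|}).
\end{equation}
Indeed $\bar C_0-G=O(|x|^{-4})$ by \cite[Theorem~4.3.1]{LL}, and its differences of order $2|\alpha|$ are $O(|x|^{-2-2|\alpha|})$ by \eqref{e:Cj}. Interpolation between these bounds gives \eqref{e:Green}.

\subsection{Existence of bulk flow}

At scale $j$ we pave $\Lambda$ by \emph{blocks} of side $r=L^j$. A \emph{polymer} $X$ is a union of blocks, and $|X|$ is their number. Two blocks \emph{touch} if they are at $\ell^\infty$ distance at most $1$, and this defines connected components. We write $X^+$ for the union of the blocks that touch $X$. \emph{Covariant} refers to translations by $r\Z^4$. For an integer $s$, and for real or complex fields, we use the seminorms
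\[
\|\vp\|_X=\max_{x\in X^+}\max_{|\alpha|\le s}r^{1+|\alpha|}|\nabla^\alpha\vp_x| .
\]
We write $\Tay_{\le p}$ and $\Tay_{<p}$ for Taylor polynomials at $\vp=0$.

The following theorem is from \cite{BBS}. Its statements are collected in \cite[Theorem~4.6, Section~4.5, Proposition~4.12]{ST}. For (b), see also \cite{BS4} for the bound on $W$, and \cite[Section~1.7, Proposition~1.17]{BS5} for the norm on $K^0$ and for independence of $N$.

\begin{theorem}\label{t:bulk}
Let $n\ge1$ and let $L$ be large. There are $\delta,\eta_0>0$ and $s_0\ge2$ such that, for $(m^2,g_0)\in[0,\delta)\times(0,\delta)$, there are sequences $g_j>0$, $\nu_j$, $z_j$ $(j\ge0)$, continuous in $(m^2,g_0)$ and independent of $N$, with the following properties.

\smallskip\noindent(a) $g_j=O(g_0)$, $g_{j+1}=g_j+O(g_j^2)$, $|z_j|+L^{2j}|\nu_j|=O(g_j)$, and
\[
\nu_{j+1}=\nu_j+(n+2)g_jC_{j+1}(0)+O(L^{-2j}g_j^2).
\]
If $m=0$, then $g_j^{-1}=(n+8)\sum_xw_j(x)^2+O(\log j)$ as $j\to\infty$.

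\smallskip\noindent(b) For $j<N$,
\[
Z_j=\mathrm{const}\sum_XK^0(X)\prod_{B\not\subset X}e^{-V_j(B)}(1+W(B)),
\]
where $K^0$ factorises over connected components. For blocks $B$ and connected $X$, the functions $W(B)$ and $K^0(X)$ are even and covariant, and depend only on the field within distance $16r$ of $B$ and $X$. They are independent of $N$ once $N$ is large in terms of $j$ and $X$. Their derivatives at $\vp=0$ of order at most $10$, in directions with $\|f\|_\Lambda\le1$ and $s=s_0$, are $O(g_j^2)$ and $O(g_j^{3+\eta_0(|X|-16)_+})$ respectively.

\smallskip\noindent(c) For small $g>0$ and $\nu-\nu_c>0$, one can choose $m^2>0$ and $g_0=O(g)$ so that \eqref{e:cov} holds with these $\nu_0,z_0$. As $\nu\downarrow\nu_c$, $m^2\to0$ and $g_0$ has a positive limit.
\end{theorem}

To avoid blocks that are single points, we merge the first two steps. That is, we replace $C_1,C_2$ by $0,C_1+C_2$, and $V_1$ by $V_0$. Then $Z_1=Z_0$, and the estimates above persist with $L$-dependent constants.

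\subsection{Cluster expansion}

We use the cluster expansion \cite{KP} in the following form. There is $c_0$ such that, if $|k(X)|\le\eps(\rho/c_0)^{|X|}$ for all connected $X$, with $\eps,\rho\le1$, then for every polymer $\Lambda'$
\begin{equation}\label{e:cluster}
\sum_{X\subset\Lambda'}\ \prod_{X'\text{ component of }X}k(X')=\exp\sum_{X\subset\Lambda'\text{ connected}}k^T(X),
\qquad|k^T(X)-k(X)|\le\eps^2\rho^{|X|}.
\end{equation}
Here $k^T(X)$ is the sum of the clusters with union $X$. It is an analytic function of the $k(X')$ with $X'\subset X$.

\begin{lemma}\label{l:Xi}
There is $\eta_1>0$ such that, for $s\ge s_0$, $j<N$ and small $g_0$,
\[
\Tay_{\le7}\log Z_j=\mathrm{const}-V_j(\Lambda)+\sum_{X\text{ connected}}\Xi(X),\qquad
\sup_{\|f\|_X\le1}|\Xi(X,f)|=O\bigl(\min\{g_j^2,g_j^{\eta_1|X|}\}\bigr).
\]
The polynomials $\Xi(X)$ are even and covariant, depend only on the field in $X^+$, and are independent of $N$ for large $N$.
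\end{lemma}

\begin{proof}
In Theorem~\ref{t:bulk}(b), factor out the product over all blocks. Replace the resulting activities by their Taylor polynomials of degree $7$, and apply \eqref{e:cluster} on $\|f\|_\Lambda\le1$. This gives terms of size $O(g_j^{2+\eta'|X'|})$ for some $\eta'>0$, indexed by connected polymers $X'$. There are also the terms $\Tay_{\le7}\log(1+W(B))$, of size $O(g_j^2)$.

Assign each term to the polymer $X$ obtained by adding $16$ layers of blocks to its index set. Then $|X|\le33^4|X'|$, and at most $2^{|X|}$ index sets give the same $X$. Multiplication of $f$ by a smooth cutoff shows that the bound needs only $\|f\|_X\le1$.
\end{proof}

\section{Non-perturbative renormalisation group coordinate}\label{s:K}

In this section we introduce a polymer representation of $Z_j$ and $Z_j^O$, state the estimates for a single step, and deduce that the limit \eqref{e:lim} exists. From here until Section~\ref{s:bare}, and in Section~\ref{s:step}, the letter $g$ denotes the running coupling $g_j$.

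\subsection{Norms}

Fix $s\ge s_0$ and a scale with $r\ge4s$. We set
\[
h=g^{-1/4},\qquad \eps=g^{1/8},\qquad A=g^{-\eta},\qquad\eta=\min\{\eta_1/8,1/16\},
\]
and $I(X)=\exp(-g\sum_{x\in X}v(\vp_x))$. For real $\vp$, let
\[
a(X,\vp)=\frac1{h^2r^2}\sum_{x\in X}|\vp_x|^2,\qquad
b(X,\vp)=\frac1{h^2}\sum_{B\subset X}\max_{x\in B^+}\max_{2\le|\alpha|\le s}r^{2+2|\alpha|}|\nabla^\alpha\vp_x|^2 .
\]
For a block $B$,
\begin{equation}\label{e:sob}
\tfrac12(a+b)(B,\vp)\le h^{-2}\|\vp\|_B^2\le C(a+b)(B,\vp).
\end{equation}
To see the upper bound, write $\vp$ on $B^+$ as an affine function plus a remainder controlled by $b$. An affine function is controlled by its mean square on $B$.

Since $\re v(\vp+\xi)\ge\frac18|\vp|^4-C|\xi|^4$, we also have
\begin{equation}\label{e:I}
|I(X,\vp+\xi)|\le\exp\bigl(-4a(X,\vp)+Cr^{-4}\#X\bigr)\qquad\text{if }|\xi_x|\le h/r\text{ on }X .
\end{equation}
This holds for any set $X$ of $\#X$ sites. Moreover $|I(B,\xi)^{\pm1}|\le2$ when $\|\xi\|_B<h$.

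We write $F(X)\prec f$ if $F(X)$ depends only on the field in $X^+$, is analytic for $\|\mathrm{Im}\,\vp\|_X<h$, and obeys $|F(X,\vp+\xi)|\le f(\vp)$ for all real $\vp$ and all $\|\xi\|_X<h$. In such bounds, $a$ and $b$ are evaluated at $(X,\vp)$. The bounds below become weaker when $s$ is increased.

A \emph{bulk coordinate} for $Z_j$ is an even covariant function $K$ of polymers which factorises over components, and is such that
\begin{equation}\label{e:K}
Z_j=c_j\sum_XI(\Lambda\setminus X)K(X),\qquad
K(X)\prec\eps A^{-|X|}e^{-2a+b/2}\quad(X\text{ connected}),
\end{equation}
with $c_j$ a constant. At scale $1$ we take $K(X)=\prod_{B\subset X}(e^{-V_0(B)}-I(B))$. The quadratic part of $V_0(B)$ is $O(g^{1/2}(1+a+b))$ by \eqref{e:sob}, so \eqref{e:K} holds for small $g$ by \eqref{e:I}.

\subsection{Observable coordinates}

Fix \emph{marked points} $x_1,\dots,x_k$. Let $Y_i=B^+$ for the block $B$ containing $x_i$, and let $Y_S=\bigcup_{i\in S}Y_i$. Consider functions $Z^S$ indexed by $S\subset\{1,\dots,k\}$, with $Z^\varnothing=Z_j$. The main example is $Z^S=Z_j^O$ with $O=\prod_{i\in S}O_i(x_i)$. \emph{Observable coordinates} are functions $K^S(X)$ of connected $X\supset Y_S$, with $K^\varnothing=K$, such that
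\begin{equation}\label{e:KS}
Z^S=c_j\sum_{X\supset Y_S}I(\Lambda\setminus X)\prod_{X'\text{ component of }X}K^{\{i\in S:\,x_i\in X'\}}(X').
\end{equation}
For $S\ne\varnothing$, the norm $\cN^S$ is the least constant such that
\[
K^S(X)\prec\cN^SA^{-|X\setminus Y_S|}e^{-a+b}.
\]
We write $\cN^S_*$ for the maximum of $\prod_{S'}\cN^{S'}$ over partitions of $S$. When $k=1$ we write $Y$, $K^1$, $\cN$, and $O_j=Z^{\{1\}}/Z_j$.

Any polymer $W$ can be forced to be occupied. Namely, we replace $K(X)$ by
\[
\sum_{X':\,X'\cup W=X}K(X')I(X\setminus X')\qquad(X\supset W),
\]
a sum of at most $2^{|W|}$ terms, and similarly in \eqref{e:KS}. This has two consequences.

\begin{itemize}
\item[(F1)] Let $W\supset Y$ be connected, and let $Q$ be a polynomial of degree $p$ in the field on $W^+$. Then $QZ_j$ has a coordinate of norm at most $C_p(CA)^{|W\setminus Y|}h^p\sup_{\|f\|_W\le1}|Q(f)|$. The growth of $Q$ is absorbed, using \eqref{e:sob}, by the gap between $e^{-2a+b/2}$ and $e^{-a+b}$. In the same way, products of local polynomials at several marked points have coordinates at scale $1$, with norms bounded uniformly in the points.
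\item[(F2)] If $W\supset Y_S$ is connected, then $Z^S$ has a coordinate with a single marked point, of norm at most $(CA)^{|W|}\cN_*^S$.
\end{itemize}

In the next lemma, the term indexed by $X$ depends only on the field in $X^+$, and its supremum is taken over $\|\xi\|_X<h$.

\begin{lemma}\label{l:ratio}
Let $g$ be small. The following expansions hold for $\|\xi\|_\Lambda<h$.

\smallskip\noindent(a) For one marked point, $O_j=K^1(Y)/I(Y)+\sum_XR(X)$, summed over connected $X\supset Y$, with
\[
\sum_XA^{|X\setminus Y|/2}\sup|R(X)|\le CA^{-1/2}\cN .
\]
(b) Suppose the marked points are at mutual distance at least $\rho r$, with $\rho$ large depending on $k$. Then $Z^S/Z_j=\prod_{i\in S}(Z^{\{i\}}/Z_j)+\sum_XR(X)$, summed over $X\supset Y_S$ with a marked point in every component, and
\[
\sum_XA^{|X\setminus Y_S|/4}\sup|R(X)|\le C_kA^{-\rho/16}\cN_*^S .
\]
\end{lemma}

\begin{proof}
Let $k(X)=K(X)/I(X)$, so that $|k(X)|\le\eps(2/A)^{|X|}$. In \eqref{e:KS}, let $X_0$ be the union of the marked components, and let $K^S(X_0)$ denote the product of their activities. We sum over the other components with \eqref{e:cluster}, and obtain
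\[
\frac{Z^S}{Z_j}=\sum_{X_0}\frac{K^S(X_0)}{I(X_0)}\exp\Bigl(-\sum_{X'\text{ touching }X_0}k^T(X')\Bigr).
\]
Expand the exponential, and index each term by the union $X$ of $X_0$ and the sets $X'$. We have $\sum_{X'}A^{|X'|/2}|k^T(X')|\le C\eps|X_0|$. There are at most $C_kC^m$ sets $X_0$ with $|X_0\setminus Y_S|=m$. Their contribution, weighted by $A^{|X\setminus Y_S|/2}$, is therefore at most $C_k(CA^{-1/2})^m\cN_*^S$. For $k=1$ and $m=0$, all terms but the first add up to $O(\eps\cN)$. This proves (a), since $\eps\le A^{-1}$.

For (b), the terms in which no component of $X$ contains two marked points are exactly the terms of the expanded product $\prod_i(Z^{\{i\}}/Z_j)$ in which the sets belonging to different $i$ do not touch. Every other term, in either expansion, has $|X\setminus Y_S|\ge\rho/4$.
\end{proof}

\subsection{A single renormalisation group step}

A step takes scale $j$ to scale $j_+=j+M$, with ratio $\lambda=L^M$. Quantities at the new scale carry a subscript $+$. Here and in Section~\ref{s:step}, constants $C$ are independent of $L$ and $\lambda$, while constants $C'$ may depend on both. Neither depends on $j$, $N$, $m^2$ or the marked points. The next theorem is proved in Section~\ref{s:step}.

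\begin{theorem}\label{t:step}
Let $s\ge s_0$, let $\lambda$ be large depending on $s$, and let $g$ be small depending on $s,L,\lambda$. Let $j_+\le N$, with $m^2L^{2N}\ge1$ in case of equality. Let $u\in[0,1]$, and let $\Ex_+$ have covariance $u(w_{j_+}-w_j)$.

Given a bulk coordinate for $Z_j$ and observable coordinates for $Z^S$, there are such coordinates at scale $j_+$ for $\Ex_+\theta Z_j$ and $\Ex_+\theta Z^S$. The new $K_+^S(U)$ depends on the old coordinates only through $K^{S'}(X)$ with $S'\subset S$ and $X\subset U$. It is independent of $N$ for large $N$ if they are. Moreover:

\smallskip\noindent(i) For one marked point the map $K^1\mapsto K^1_+$ is linear, and for every $p\ge0$
\begin{equation}\label{e:step1}
\cN_+\le\bigl(C_p\lambda^{-p}+C_p'A^{-1/2}\bigr)\cN+C_p\sup_{\|\xi\|_\Lambda<h}|\Tay_{<p}O_j(\xi)| .
\end{equation}
(ii) If $|S|\ge2$ and the marked points are at mutual distance at least $\rho_0(k)r$, then
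\begin{equation}\label{e:step2}
\cN_+^S\le C_k'A^{-1/2}\cN^S+C_k'\sum\prod_{S'}\cN^{S'},
\end{equation}
where the sum is over the partitions of $S$ into at least two parts.
\end{theorem}

Thus, apart from a strongly contracted remainder, the whole coordinate of an observable is controlled by finitely many Taylor coefficients of the function $O_j$. That function does not depend on the choice of coordinates.

\subsection{Infinite volume limit}

We first iterate Theorem~\ref{t:step} with $s=s_0$ and $\lambda=L$. This step and Theorem~\ref{t:bulk} impose the only conditions on $L$ and on the bare coupling. For fixed $j$ and $X$, the coordinates do not depend on $N$ when $N$ is large, so they define coordinates on $\Z^4$. By Lemma~\ref{l:ratio} the Taylor coefficients of $O_j$ converge as $N\to\infty$, uniformly in $(m^2,g_0)$ near the critical values. All the estimates above pass to the limit.

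\begin{prop}\label{p:limit}
For $O\in\cO$, the limit \eqref{e:lim} exists and equals $\lim_{j\to\infty}O_j\{0\}$, where $O_j$ is computed on $\Z^4$ at $\nu=\nu_c$, that is, with $m=0$.
\end{prop}

\begin{proof}
Suppose $Z_j^O-O_j\{0\}Z_j$ has a coordinate of norm $\cN_j'$. For $p=1$ the last term of \eqref{e:step1} vanishes. So $Z_{j+1}^O-O_j\{0\}Z_{j+1}$ has a coordinate of norm at most $(C/L+C'A^{-1/2})\cN_j'$. By Lemma~\ref{l:ratio}(a), $|O_{j+1}\{0\}-O_j\{0\}|$ is at most $C$ times this. By (F1), $Z_{j+1}$ itself has a coordinate of norm at most $C$. We can therefore arrange that
\begin{equation}\label{e:half}
\cN_{j+1}'\le\tfrac12\cN_j',\qquad|O_{j+1}\{0\}-O_j\{0\}|\le\cN_j' .
\end{equation}
Hence $|\la O\ra_{g,\nu,N}-O_j\{0\}|\le C_O2^{-j}$, uniformly for $\nu$ near $\nu_c$ and $m^2L^{2N}\ge1$. For fixed $j$, the value $O_j\{0\}$ is continuous in $(m^2,g_0)$ on each torus, including at $m=0$, and it converges uniformly as $N\to\infty$. Now let $N\to\infty$, then $\nu\downarrow\nu_c$, and finally $j\to\infty$.
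\end{proof}

\section{Renormalisation group flow of observables}\label{s:flow}

From now on we work on $\Z^4$ with $m=0$. The parameter $L$ is fixed, and all constants may depend on it. Let $t=t_j=\log r$. By \eqref{e:Cj} and \eqref{e:Green}, $\sum_xw_j(x)^2=t/(8\pi^2)+O(1)$. Theorem~\ref{t:bulk}(a) then gives
\begin{equation}\label{e:gj}
g=\frac1{\beta t}+O\Bigl(\frac{\log t}{t^2}\Bigr),\qquad
\nu_j+(n+2)g\bar C_j(0)=O(g^2r^{-2}).
\end{equation}
The second formula comes from summing the recursion for $\nu_i$ over $i\ge j$.

Fix $D$ and let $s=\max\{s_0,D+1\}$. We choose $\lambda=L^M$ large depending on $D$, and then $j_0$ large depending on $\lambda$. We take steps of ratio $L$ up to scale $j_0$, and steps of ratio $\lambda$ with the new $s$ thereafter. This is permitted because $g_j\to0$. In what follows $j$ runs through $j_0,j_0+M,j_0+2M,\dots$, and constants do not depend on $j_0$ until it has been fixed.

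\subsection{Norms on polynomials and the operator $\Loc$}

Place the marked point at the origin. For $\mu\ge0$, let
\[
\|f\|_{j,\mu}=\sup_y\max_{|\alpha|\le s}e^{-\mu|y|_\infty/r}r^{1+|\alpha|}|\nabla^\alpha f_y| .
\]
We consider polynomials $F=\sum_pF^{(p)}$ of bounded degree which are convergent sums of local polynomials. We identify $F^{(p)}$ with a symmetric $p$-linear form, and set
\[
|F|_j=\sum_p\sup\Bigl\{|F^{(p)}(f_1,\dots,f_p)|:\ \|f_i\|_{j,\mu_i}\le1,\ \sum_i\mu_i\le1\Bigr\}.
\]
Constants may depend on the bound on the degree. Clearly $|FF'|_j\le C|F|_j|F'|_j$ and $|F^{(p)}|_{j_+}\le\lambda^{-p}|F^{(p)}|_j$. By Lemma~\ref{l:ratio}(a) and Cauchy's estimate, the Taylor coefficients of $O_j$ obey
\begin{equation}\label{e:apriori}
|O_j^{(p)}|_j\le C_ph^{-p}\cN_j .
\end{equation}

Two operations are bounded in these norms. The first is $\cL_C=\frac12\sum_{x,y}C(x-y)\,\partial_{\vp_x}\!\cdot\partial_{\vp_y}$, for $C=\bar C_j$ or $C=\bar C_j-\bar C_{j_+}$. Indeed, $C$ is an integral of products of plane waves $e_k$ against $\hat C(k)\ge0$, and $\int\hat C(k)\|e_k\|_{j,0}^2\,dk$ is bounded by \eqref{e:Cj}. The same holds for $|\cdot|_{j_+}$, with a constant $C'$.

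The second is the derivative $\partial_UF$ in the direction of a polynomial map $U$ from fields to fields which commutes with all translations. Put $|U|_j=\max_{|\alpha|\le s}|r^{1+|\alpha|}\nabla^\alpha U_0|_j$. Translation gives $\|U^{(p)}(f_1,\dots,f_p)\|_{j,\sum\mu_i}\le C|U|_j\prod_i\|f_i\|_{j,\mu_i}$, and hence $|\partial_UF|_j\le C|U|_j|F|_j$.

We regard $\cP$ as a subspace of $\cO$ by reading $\partial^\alpha\vp$ as $\nabla^\alpha\vp_0$. Let $\Loc F\in\cP_{\le D}$ be obtained by substituting the Newton series $\vp_y=\sum_\alpha\binom y\alpha\nabla^\alpha\vp_0$ into $F$ and keeping the terms of dimension at most $D$. This projection does not depend on the scale.

\begin{lemma}\label{l:loc}
We have $|\Loc F|_j\le C|F|_j$ and $|F-\Loc F|_{j_+}\le C\lambda^{-D-1}|F|_j$. For $P\in\cP_{\le D}$, the norm $|P|_j$ is comparable to $\sum_dr^{-d}|P_d|$, where $|\cdot|$ is any fixed norm.
\end{lemma}

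\begin{proof}
Terms of degree $p>D$ contract by $\lambda^{-p}$. Suppose $1\le p\le D$ and $\|f\|_{j_+,1}\le1$. Write $f=T_0f+\dots+T_Df$, where $T_if$ is the part of order $i$ of the Newton series for $i<D$, and $T_Df$ is the remainder. The differences of $T_Df$ of order less than $D$ vanish at $0$. Summation along a path from $0$ therefore gives $\|T_if\|_{j,1/p}\le C\lambda^{-1-i}$ for every $i\le D$, provided $\lambda\ge2D$.

Expand $F^{(p)}(f_1,\dots,f_p)$ accordingly. The terms with $\sum_l(1+i_l)\le D$ make up $\Loc F^{(p)}$, and each of the others is $O(\lambda^{-D-1}|F|_j)$. The remaining statements follow by testing on the polynomials $r^{-1-|\alpha|}\binom y\alpha$.
\end{proof}

\subsection{Perturbative flow}

Fix a degree $E\ge2$. We describe $O_j$ by its coefficients in a Wick-ordered basis, namely by
\[
\tilde O_j=e^{\cL_{\bar C_j}}\Tay_{\le E}O_j .
\]
As in \eqref{e:star}, let $F\star_CF'=\sum_{k\ge1}\frac1{k!}\la\nabla^kF,C^{\otimes k}\nabla^kF'\ra$ be the sum of all nonempty contractions between $F$ and $F'$. Define
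\[
\cD_jF=\sum_x\bigl(F\star_{\bar C_j}-F\star_{\bar C_{j_+}}\bigr)\bigl(gv(\vp_x)+z_j\tau_{\Delta,x}\bigr).
\]

\begin{prop}\label{p:pt}
For any observable coordinate of norm $\cN_j$, and any $F$,
\begin{equation}\label{e:pt}
|\tilde O_{j_+}-\tilde O_j+\cD_j\tilde O_j|_{j_+}\le C'\bigl(g^2|\tilde O_j|_j+h^{1-E}\cN_j\bigr),
\qquad|\cD_jF|_{j_+}\le C'g|F|_j .
\end{equation}
\end{prop}

\begin{proof}
In this proof, $C_\circ=\bar C_j-\bar C_{j_+}$, $\cL=\cL_{C_\circ}$, and all norms are $|\cdot|_{j_+}$. For $u\in[0,1]$, convolve $Z_j$ and $Z_j^O$ with the Gaussian of covariance $uC_\circ$. Call the results $Z_u$ and $Z_u^O$, and put $O_u=Z_u^O/Z_u$ and $U_u=-C_\circ\nabla\log Z_u$. The heat equation gives
\begin{equation}\label{e:pol}
\partial_uO_u=\cL O_u-\partial_{U_u}O_u,\qquad\partial_uU_u=\cL U_u-\partial_{U_u}U_u .
\end{equation}
These hold near $\vp=0$ on each torus, and hence for the Taylor coefficients on $\Z^4$.

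Theorem~\ref{t:step} applies for each $u$, and with $p=0$ it bounds the norm of the new observable coordinate by $C\cN_j$. By \eqref{e:apriori}, and by \eqref{e:cluster} applied to $Z_u$,
\begin{equation}\label{e:apu}
|O_u^{(p)}|\le C_p'h^{-p}\cN_j,\qquad|U_u^{(p)}|\le C_p'h^{-p-1}.
\end{equation}

We first improve the bound on $U_u$. It is odd, and its terms of degree at least $7$ are $O(g^2)$ by \eqref{e:apu}. By Lemma~\ref{l:Xi}, its part $U_u'$ of degree at most $6$ starts from $C_\circ\nabla V_j+O(g^2)$. By \eqref{e:pol} and \eqref{e:apu}, $|\partial_uU_u'|\le C'(|U_u'|+g^2)$. Gronwall's inequality gives $|U_u'|\le C'g$, so the quadratic term in \eqref{e:pol} is $O(g^2)$. Thus, up to any fixed degree,
\[
U_u=U_u^1+O(g^2),\qquad U_u^1=C_\circ\nabla e^{u\cL}V_j .
\]

Next let $F_u=\Tay_{\le E}O_u$. The error made by replacing $O_u$ with $F_u$ in \eqref{e:pol} involves only coefficients of $O_u$ of degree at least $E-1$. Therefore
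\[
\partial_uF_u=\cL F_u-\partial_{U_u^1}F_u+O(g^2|F_u|+h^{1-E}\cN_j),
\]
and $|F_u|\le C'(|\tilde O_j|_j+h^{1-E}\cN_j)$ by Gronwall's inequality.

Put $\bar C_u=\bar C_j-uC_\circ$ and $\tilde F_u=e^{\cL_{\bar C_u}}F_u$. We use the identity $e^{\cL_C}(FF')=\tilde F\tilde F'+\tilde F\star_C\tilde F'$, in which $\tilde F=e^{\cL_C}F$. It shows that, for any $F$,
\begin{equation}\label{e:wick}
e^{\cL_{\bar C_u}}\partial_{U_u^1}e^{-\cL_{\bar C_u}}F=-\frac{d}{du}\sum_xF\star_{\bar C_u}\tilde V_x,
\qquad\tilde V=e^{\cL_{\bar C_j}}V_j .
\end{equation}
The operator on the left has norm $O(g)$. By \eqref{e:gj}, $\tilde V=gv+z_j\tau_\Delta+O(g^2r^{-2})\tau+\mathrm{const}$. So the integral of \eqref{e:wick} over $u\in[0,1]$ is $\cD_jF+O(g^2|F|)$, which gives the second bound in \eqref{e:pt}.

Finally, $\partial_u\tilde F_u$ is minus \eqref{e:wick} evaluated at $F=\tilde F_u$, up to the permitted error. In particular $\tilde F_u-\tilde F_0=O(g|\tilde O_j|_j+h^{1-E}\cN_j)$. We may thus replace $\tilde F_u$ by $\tilde F_0=\tilde O_j$ in \eqref{e:wick}, and integration gives the first bound.
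\end{proof}

The next lemma identifies the part of $\cD_j$ that preserves the dimension.

\begin{lemma}\label{l:Gamma}
For $d\le D$, the block of $\Loc\cD_j$ that maps $\cP_d$ to $\cP_d$ equals $g_jB_j$, where
\[
\sum_{j_0\le j'<j}B_{j'}=\beta t_j\Gamma+O(1)\qquad(j\to\infty).
\]
\end{lemma}

\begin{proof}
A single contraction with $\tau_\Delta$ replaces $\nabla^\alpha\vp_0$ by $-\nabla^\alpha\Delta(C_\circ*\vp)_0$. This vanishes on polynomials of degree less than $|\alpha|+2$, so it raises the dimension. A double contraction removes two fields and lowers the dimension. Thus only $v$ contributes.

Consider the term in which $\nabla^{\alpha_1}\vp_0,\dots,\nabla^{\alpha_k}\vp_0$ are contracted with $v(\vp_x)$. Expand the remaining $4-k$ fields at $x$ in Newton series. The terms of dimension $d$ carry polynomials $q(x)$ of degree $\sum_l|\alpha_l|+2k-4$, whose leading parts are those of the Taylor series in \eqref{e:star}. The sum over scales telescopes to
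\[
\sum_xq(x)\Bigl(\prod_l(\nabla^{\alpha_l}\bar C_{j_0})(-x)-\prod_l(\nabla^{\alpha_l}\bar C_j)(-x)\Bigr).
\]
The summand vanishes for $|x|>2r$. For $|x|\le2r$, the second product contributes $O(r^{-4})$ per site, and $O(1)$ in total. By \eqref{e:Green}, the first product times $q(x)$ is a homogeneous function of degree $-4$, plus $O(|x|^{-5})$. Its sum is $\log r$ times the integral of that function over the unit sphere, plus $O(1)$. Comparison with \eqref{e:Gamma} completes the proof.
\end{proof}

\subsection{Complete flow}

We now take $E=D+11$. Call $P\in\cP_d$ \emph{pure}, with exponent $\gamma$, if it lies in the generalised eigenspace of $\Gamma$ for the eigenvalue $\gamma$.

\begin{prop}\label{p:flow}
There are linear maps $[\,\cdot\,]$ and $\scl$ commuting with $O(n)$, with $[1]=1$ and $\scl[P]=P$, such that
\begin{equation}\label{e:flow}
|\tilde O_j-t^{-\Gamma}P|_j=O(\sigma_j/t),\qquad\cN_j=O(h^{D+2}\sigma_j)
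\end{equation}
in each of the following cases:

\smallskip\noindent(a) $O=[P]$ with $P\in\cP_d$ pure of exponent $\gamma$, and $\sigma_j=r^{-d}t^{-\re\gamma}(\log t)^c$;

\noindent(b) $\scl O=0$, $P=0$, and $\sigma_j=r^{-D-2/3}$.

\smallskip\noindent The bound on $\cN_j$ is uniform in the position of the marked point.
\end{prop}

\begin{proof}
\emph{Step 1: a closed system.} For any sequence of observable coordinates generated by Theorem~\ref{t:step}, set
\[
P_j=\Loc\tilde O_j,\qquad x_j=\sum_dr^{-d}|P_{j,d}|,\qquad
y_j=g^{-1}|\tilde O_j-P_j|_j+h^{-D-2}\cN_j .
\]
Let $\vartheta=\lambda^{-D-3/4}$. For large $\lambda$ and $j_0$, the bound \eqref{e:step1} with $p=D+2$ gives
\begin{equation}\label{e:M}
h_+^{-D-2}\cN_{j_+}\le\tfrac12\vartheta\,h^{-D-2}\cN_j+C|\tilde O_j|_j .
\end{equation}
Our choice of $E$ makes $h^{1-E}=g^2h^{-D-2}$. So \eqref{e:M}, Proposition~\ref{p:pt} and Lemma~\ref{l:loc} give
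\begin{equation}\label{e:sys}
y_{j_+}\le\vartheta y_j+C'x_j,\qquad
|P_{j_+}-P_j+\Loc\cD_jP_j|_{j_+}\le C'g^2(x_j+y_j).
\end{equation}

\emph{Step 2: reduction to finite dimensions.} Let $\cS$ be the space of sequences that start at scale $j_0$ from the coordinate (F1) of $QZ_{j_0}$, with $Q\in\cP_{\le D}$. For these, $\tilde O_{j_0}=e^{\cL_{\bar C_{j_0}}}Q\in\cP_{\le D}$, and hence $y_{j_0}\le Cx_{j_0}$.

Choose $\Omega\ge C+4\lambda^DC'$. If $y_j\le\Omega x_j$ and $j_0$ is large, then \eqref{e:sys} gives $x_{j_+}\ge\frac12\lambda^{-D}x_j$ and $y_{j_+}\le(\vartheta\Omega+C')x_j\le\Omega x_{j_+}$. By induction,
\begin{equation}\label{e:cone}
y_j\le\Omega x_j,\qquad x_{j_+}\ge\tfrac12\lambda^{-D}x_j\qquad\text{on }\cS\text{, for all }j .
\end{equation}
Thus, for each $j$, the map from $\cS$ to $\cP_{\le D}$ given by $P_j$ is injective, and so it is bijective. We now fix $j_0$.

Every element of $\cS$ comes from a local polynomial. Gaussian integration by parts gives
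\[
\vp_x\,\Ex_w\theta F=\Ex_w\theta\Bigl(\vp_xF-\sum_yw(x-y)\partial_{\vp_y}F\Bigr).
\]
Since $w=w_{j_0}$ has finite range, repeated use of this shows that $QZ_{j_0}=Z^O_{j_0}$ for some $O\in\cO$. The map $Q\mapsto O$ is linear and commutes with $O(n)$.

\emph{Step 3: asymptotic integration.} Number the scales by $i=0,1,\dots$, and put $p_i=(r_i^{-d}P_{i,d})_d$. Let $\Theta$ act on $\cP_d$ as $\lambda^{-d}$. By \eqref{e:sys} and \eqref{e:cone}, on $\cS$ there is a linear recursion
\[
p_{i+1}=\Theta(1+F_i)p_i,\qquad F_i=O(1/t_i).
\]
By Lemma~\ref{l:Gamma} and \eqref{e:gj}, the block diagonal part of $F_i$ is
\[
-\frac{t_{i+1}-t_i}{t_i}\,\Gamma-\frac{H_{i+1}-H_i}{\beta t_i}+O\Bigl(\frac{\log t_i}{t_i^2}\Bigr),
\]
with $H_i$ bounded and block diagonal.

For large $i$ we substitute $p_i=(1+Q_i)q_i$. The block diagonal part of $Q_i$ is $-H_i/(\beta t_i)$. For $d\ne d'$, its $(d,d')$ block solves $\lambda^{d-d'}Q_{i+1}-Q_i=F_i$. A geometric sum over either later or earlier indices gives a solution of size $O(1/t_i)$. With $\Phi_i$ acting on $\cP_d$ as $r_i^{-d}t_i^{-\Gamma}$, the recursion becomes
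\[
q_{i+1}=(\Phi_{i+1}\Phi_i^{-1}+R_i)q_i,\qquad R_i=O(t_i^{-2}\log t_i).
\]

Let $P\in\cP_d$ be pure with exponent $\gamma$. Let $\Pi$ be the spectral projection onto the sum of the $\cP_{d'}$ with $d'>d$ and of the generalised eigenspaces in $\cP_d$ with $\re\gamma'\ge\re\gamma+1$. Choose $\epsilon\in(0,\frac12)$ so that the other eigenvalues in $\cP_d$ have $\re\gamma'<\re\gamma+1-2\epsilon$. Any solution of
\[
q_i=\Phi_iP+\sum_{i_1\le l<i}\Phi_i\Phi_{l+1}^{-1}\Pi R_lq_l-\sum_{l\ge i}\Phi_i\Phi_{l+1}^{-1}(1-\Pi)R_lq_l\qquad(i\ge i_1)
\]
solves the recursion. If $|q_l|\le r_l^{-d}t_l^{-\re\gamma+\epsilon}$, both sums are $O(r_i^{-d}t_i^{-\re\gamma+\epsilon-1}(\log t_i)^c)$. So for large $i_1$ there is a solution, by contraction in this weighted supremum norm. It satisfies $q_i=O(\sigma_i)$, and a second substitution gives $q_i=\Phi_iP+O(\sigma_i/t_i)$, after increasing $c$.

This defines an element of $\cS$, and hence a local polynomial $[P]$. We do this for a basis of pure elements, taking $[1]=1$, and extend linearly. Then we average the map over $O(n)$, which preserves the asymptotics. The first bound of \eqref{e:flow} follows in case (a), because $|\tilde O_j-P_j|_j\le g\Omega x_j$.

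The map from $\cP_{\le D}$ to $\cS$ is injective. Indeed, in a nonzero combination of pure elements, those with least $d$, and then least $\re\gamma$, dominate all the error terms. It is therefore bijective.

\emph{Step 4: general observables.} Let $O\in\cO$, and let $\mathbf o$ be its sequence of coordinates. Let $\mathbf s_i\in\cS$ have the same $P_i$ as $\mathbf o$, and let $e_i=y_i(\mathbf o-\mathbf s_i)$. Since $x_i(\mathbf o-\mathbf s_i)=0$, \eqref{e:sys} gives
\[
y_{i+1}(\mathbf o-\mathbf s_i)\le\vartheta e_i,\qquad x_{i+1}(\mathbf s_{i+1}-\mathbf s_i)\le C'g^2e_i .
\]
With \eqref{e:cone}, $e_{i+1}\le2\vartheta e_i$ for large $i$, so $e_i=O((2\vartheta)^i)$. Also by \eqref{e:cone},
\[
x_l(\mathbf s_{i+1}-\mathbf s_i)=O\bigl((2\lambda^D)^{i-l}(2\vartheta)^i\bigr)\qquad(l\le i).
\]
Since $4\lambda^D\vartheta\le\frac12$, the sequence $\mathbf s_i$ converges to some $\mathbf s\in\cS$. Moreover $(x_i+y_i)(\mathbf o-\mathbf s)=O((2\vartheta)^i)$, which is $O(r_i^{-D-2/3}/t_i)$.

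By \eqref{e:cone}, no other element of $\cS$ approximates the sequence $\tilde O_j$ this well. We define $\scl O$ by requiring that $[\scl O]$ correspond to $\mathbf s$. By uniqueness, $\scl$ is linear, commutes with $O(n)$, and obeys $\scl[P]=P$. This proves the first bound of \eqref{e:flow} in case (b).

Finally, the function $O_j$ is covariant under all lattice translations of the observable, so \eqref{e:M} holds for any marked point. Since $\sigma_{j_+}\ge2\vartheta\sigma_j$ for large $j$, it gives the bound on $\cN_j$ in both cases.
\end{proof}

\section{Analysis of renormalisation group flow}

\subsection{Proof of Theorem~\ref{t:main}}

We first show that the expectation of an observable can be read off at any large scale.

\begin{lemma}\label{l:tail}
Let $O\in\cO$, let $E\ge2$ be arbitrary, and let $j$ be large depending on $E$. If $Z_j^O$ has a coordinate with one marked point and norm $\cN_j$, then
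\[
|\la O\ra-\tilde O_j\{0\}|\le C'\bigl(g|\tilde O_j|_j+h^{1-E}\cN_j\bigr).
\]
\end{lemma}

\begin{proof}
As in \eqref{e:half}, after $i$ further steps the observable $O$ minus a constant has a coordinate of norm $\cN_i'\le C2^{-i}\cN_j$. Let $u_i$ be the norm of the non-constant part of $\tilde O$ at that scale. We apply Proposition~\ref{p:pt} to the subtracted observable. It shows that $\tilde O\{0\}$ changes by $O(gu_i+h^{1-E}\cN_i')$ in one step, and that
\[
u_{i+1}\le\tfrac12u_i+C'h^{1-E}\cN_i' .
\]
Here we may keep the values of $g$ and $h$ at scale $j$, by \eqref{e:gj}. Now sum over $i$. Since $u_i\to0$, the limit of $\tilde O\{0\}$ is the limit in Proposition~\ref{p:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Existence of the limit is Proposition~\ref{p:limit}. Part (i) follows from Proposition~\ref{p:flow} and Lemma~\ref{l:tail}, on letting $j\to\infty$.

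Let each of $O_1,\dots,O_k$ be as in Proposition~\ref{p:flow}(a) or (b), with associated $P_i$ and $\sigma_{i,j}$. Choose $\rho\ge\rho_0(k)$ so large that $A^{-\rho/16}h^{k(D+2)}\le g$. Let $j$ be the last scale with $\rho r\le R/\kappa$, so that $r\asymp R$. Put $\sigma=\prod_i\sigma_{i,j}$ and $O=\prod_iO_i(x_i)$. We claim that
\begin{equation}\label{e:claim}
\la O\ra=\GG(t^{-\Gamma}P_1,\dots,t^{-\Gamma}P_k)+O(\sigma/t).
\end{equation}

In one step, each $h^{D+2}\sigma_{i,j}$ decreases by at most a constant factor, whereas $A^{-1/2}\to0$. So \eqref{e:step2}, \eqref{e:flow} and induction on $|S|$ give
\[
\cN_j^S=O\Bigl(\prod_{i\in S}h^{D+2}\sigma_{i,j}\Bigr),
\]
uniformly in the points. At scale $j$ the points lie in a cube of boundedly many blocks. By (F2), $Z_j^O$ therefore has a coordinate with the single marked point $x_1$, of norm $O(h^{c_1}\sigma)$ for some constant $c_1$. Choose $E'\ge\max\{E,kD,c_1+5\}$.

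The norms $|\cdot|_j$ centred at the different $x_i$ are comparable. By \eqref{e:flow} and \eqref{e:apriori},
\[
\Tay_{\le E'}(O_i(x_i))_j=(e^{-\cL_{\bar C_j}}t^{-\Gamma}P_i)(x_i)+O(\sigma_{i,j}/t).
\]
By Lemma~\ref{l:ratio}(b) and the choice of $\rho$, it follows that
\[
\Tay_{\le E'}O_j=\prod_i(e^{-\cL_{\bar C_j}}t^{-\Gamma}P_i)(x_i)+O(\sigma/t).
\]
We apply Lemma~\ref{l:tail} with $E'$ in place of $E$. Up to $O(\sigma/t)$, it shows that $\la O\ra$ is the expectation of this product of Wick polynomials for the Gaussian field with covariance $\bar C_j$. That expectation involves $\bar C_j$ only at separations larger than $r$, where it equals $\bar C_0$. Now \eqref{e:Green} gives \eqref{e:claim}.

To deduce (ii) and (iii), expand $(\log R)^\Gamma P_i$ in a fixed basis of pure elements. An element with exponent $\gamma$ has a coefficient of size $O((\log R)^{\re\gamma}(\log\log R)^c)$. Also $t=\log R+O(1)$, so $t^{-\Gamma}(\log R)^\Gamma=1+O(1/\log R)$. Both statements now follow from \eqref{e:claim} by multilinearity.
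\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:weg}]
Let $P'$ be the spectral projection of $P$ onto the generalised eigenspace for $\gamma=\gamma_{q,l}$. By \eqref{e:gamma} and the invariance of $\cI$, both $P'-P$ and $(\Gamma-\gamma)P'$ lie in $\cI$. Hence $t^{-\Gamma}P'\equiv t^{-\gamma}P\pmod\cI$. Take $\Phi_P=[P']$ and apply \eqref{e:claim}.

To mix different degrees, we need a choice of $\Phi_P$ that serves for all $D$. Take the one constructed with $D=2q+l$. For any larger $D$, choose the new scales as a subsequence of the old ones. The old $\tilde O_j$ obeys the first bound of \eqref{e:flow}, with the old $\sigma_j$. So does the new one, because the norm for larger $s$ is weaker and the additional Taylor coefficients are $O(g^2\sigma_j)$ by \eqref{e:apriori}. The second bound then follows from \eqref{e:M}. These two bounds are all that the proof of \eqref{e:claim} uses.
\end{proof}

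\subsection{Proof of Theorem~\ref{t:bare}}\label{s:bare}

In this subsection $g$ and $\vp$ are the original coupling and field. Symmetry identifies the leading term of $\scl O$, and the main task is to prove that it is nonzero. We use two families of monomials, which we call \emph{sectors}.
\begin{itemize}
\item For $n\ge1$: monomials in the $\vp_x^i$ of odd total degree in component $1$ and of even total degree in each other component. Here we put $l=1$ and $H=\vp^1$.
\item For $n\ge2$ and $l\ge1$: monomials in $z_x,\bar z_x,\vp_x^3,\dots,\vp_x^n$ with $\deg z-\deg\bar z=l$ and with even total degree in each of the components $3,\dots,n$. Here $H=z^l$.
\end{itemize}
In each case the multiples of $H$ are the only elements of $\cP_{\le l}$ with the symmetry of the sector. So $\Gamma H=\gamma_{0,l}H$. For $D\ge l$ and $M$ in the sector,
\[
\scl M=\alpha(M)H+(\text{terms of dimension greater than }l)
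\]
for some number $\alpha(M)$, and we extend $\alpha$ linearly. It is not identically zero, since $[H]$ is a combination of monomials of the sector and $\alpha([H])=1$.

\begin{lemma}\label{l:pos}
On each sector, the numbers $\alpha(M)$ are real, nonzero, and all of the same sign.
\end{lemma}

\begin{proof}
Let $M^*=M$ in the first sector. In the second, let $M^*$ be the image of $M$ under the reflection that exchanges $z$ and $\bar z$. By Theorem~\ref{t:main}, there is $c_l>0$ such that
\begin{equation}\label{e:alpha}
c_l\,\alpha(M)\alpha(M')=\lim_{|x|\to\infty}|x|^{2l}(\log|x|)^{2\gamma_{0,l}}\la M\,M'^*(x)\ra .
\end{equation}
Call $(\vp^i_y)^2$ or $z_y\bar z_y$ a \emph{pair}, using the variables of the sector. Expansion of $e^{\sum\vp_x\cdot\vp_y}$ gives the first Griffiths inequality in the form $\la M f\,M'^*(x)\ra\ge0$, where $f$ is any nonnegative polynomial in the pairs.

With $f=1$, it follows that $\alpha$ is real and of constant sign, say $\alpha\ge0$. The Cauchy--Schwarz inequality gives $\alpha(Mf)^2\le\alpha(M)\alpha(Mf^2)$ for a pair $f$. So the set of monomials on which $\alpha$ vanishes is closed under multiplication by pairs.

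Next, integrate by parts in finite volume, pass to the limit \eqref{e:lim}, and use \eqref{e:alpha}. For a monomial $M$ with $M\vp_y^i$ in the sector, we obtain
\begin{equation}\label{e:SD}
\alpha\Bigl(\frac{\partial M}{\partial\vp_y^i}\Bigr)+\sum_{y'\sim y}\alpha(M\vp_{y'}^i)
=\alpha\bigl(M\vp_y^i\,(g|\vp_y|^2+\nu_c+8)\bigr).
\end{equation}
The same holds with $z_y$ or $\bar z_y$ in place of $\vp_y^i$, and with the derivative $2\partial/\partial\bar z_y$ or $2\partial/\partial z_y$. If $\alpha(M\vp_y^i)=0$, the right side vanishes, and hence so does each term on the left.

The zero set of $\alpha$ is therefore also closed under deleting a pair, and under moving one factor to a neighbouring site. These operations connect any two monomials of the sector. Since $\alpha\not\equiv0$, the zero set is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bare}]
(i) Take $D=\max_il_i$ and let $A_l=\alpha(z_0^l)\ne0$. The $O(n)$-orbit of $z^l$ spans the harmonic polynomials of degree $l$. So each such $H$ has $\Gamma H=\gamma_{0,l}H$, and $\scl H(\vp_0)=A_lH$ plus terms of higher dimension. Theorem~\ref{t:main} now gives \eqref{e:harm}.

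The first Griffiths inequality for $\la z_{x_1}\cdots z_{x_l}\bar z_{x_{l+1}}^{\,l}\ra$ shows that $A_1^lA_l>0$. Both the expectation and $\GG$ in \eqref{e:harm} vanish unless $\sum_il_i$ is even, so we may replace $A_l$ by $|A_l|$. This number is determined by the case $k=2$, and so it does not depend on $D$.

(ii) For odd $p$, apply Lemma~\ref{l:pos} to $(\vp_0^1)^p$ in the first sector.

For even $p$ and $n\ge2$, take $D=2$. By symmetry,
\[
\scl\,(\vp_0^i)^p=c_0+c_1\bigl((\vp^i)^2-\tfrac1n|\vp|^2\bigr)+c_2|\vp|^2 .
\]
The last two terms are eigenvectors of $\Gamma$, with eigenvalues $\frac2{n+8}<\frac{n+2}{n+8}$. The part of $(\vp_0^1)^p=2^{-p}(z_0+\bar z_0)^p$ with $\deg z-\deg\bar z=2$ is a nonzero multiple of a single monomial. So $c_1\ne0$ by Lemma~\ref{l:pos}. The term with $c_1$ dominates, and it gives the factor $2c_1^2(\delta_{ij}-\frac1n)G(x)^2$.

For even $p$ and $n=1$, take $D=2$ and let $\alpha(M)$ be the coefficient of $\vp^2$ in $\scl M$, for even $M$. Since $\gamma_{1,0}=\frac13$, it remains to show that $\alpha(\vp_0^p)\ne0$. The formula \eqref{e:alpha} now holds for truncated correlations, with the normalisation $|x|^4(\log|x|)^{2/3}$. By the second Griffiths inequality \cite{Gin} we may assume $\alpha\ge0$ on monomials. By \cite[Theorem~1.2]{ST}, $\alpha(\vp_0^2)>0$. In finite volume, for even $q$,
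\[
q^{-1}\la\vp_0^q;\vp_x^2\ra=\int_0^\infty u^{q-1}\la\mathbf 1_{|\vp_0|>u};\vp_x^2\ra\,du .
\]
The integrand is nonnegative, by the same inequality for even increasing functions \cite{Gin}. So $m_q=q^{-1}\alpha(\vp_0^q)$ obeys $m_{q+2}^2\le m_qm_{q+4}$ for even $q\ge2$. If $m_p=0$, it follows that $m_4=m_6=0$. The identity \eqref{e:SD} holds for this $\alpha$ too, and with $M=\vp_0^3$ it gives $\alpha(\vp_0^2)=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t:step}}\label{s:step}

The proof consists of one expansion, in which we integrate, pass to larger blocks, and remove the constant and quadratic parts of $K$. No coupling constants have to be tuned, because Lemma~\ref{l:Xi} already tells us that the relevant and marginal parts of $K$ have a small total.

\subsection{Preliminary estimates}

Let $\bar X$ be the smallest scale-$j_+$ polymer containing $X$. A connected $X$ is \emph{small} if $|X|\le64$, and \emph{large} otherwise. A walk around a spanning tree of $X$ has fewer than $2|X|$ steps, and a stretch of fewer than $\lambda$ steps meets at most $16$ large blocks. Hence, for connected $X$ and $\lambda\ge256$,
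\begin{equation}\label{e:closure}
|\bar X|\le16+|X|/8,\qquad\text{and so }|\bar X|\le|X|/2\text{ if $X$ is large}.
\end{equation}

Fix a connected scale-$j_+$ polymer $U$. Let $\psi=\vp+\xi$, with $\vp$ real and $\|\xi\|_{+,U}<h_+$. Define
\[
\fn(U)=|U|+(a_++b_+)(U,\vp),\qquad
\omega(X)=\exp\bigl(-4a_+(X,\vp)+2b(X,\vp)\bigr)\quad(X\subset U).
\]
Here $|U|$ counts large blocks, and $X$ is a scale-$j$ polymer. Since $g_+/g$ is close to $1$, we have $a(X)\ge\frac12\lambda^2a_+(X)$, $b(U)\le2\lambda^{-2}b_+(U)$, and $\|\xi\|_X\le h/2$. With \eqref{e:sob} and \eqref{e:I}, this gives
\begin{equation}\label{e:scale}
\omega(U)e^{\fn(U)/4}\le e^{|U|}e^{-2a_++b_+/2},\qquad
\frac{\|\psi\|_X}h\le\frac C\lambda\,\fn(\bar X)^{1/2},\qquad
|I_+(X,\psi)|\le C^{|U|}\omega(X).
\end{equation}
In particular, any power of $\fn(U)$ can be absorbed when passing from $\omega(U)$ to the bound required at the new scale.

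Let $\zeta$ be the fluctuation field, and let $\chi(X)=\exp(c'\sum_{B\subset X}\|\zeta\|_B^2)$. If $c'>0$ is small, depending on $s,L,\lambda$, then
\begin{equation}\label{e:chi}
\Ex_+\chi(U)\le2^{|U|}.
\end{equation}
Indeed, the lattice Sobolev inequality bounds the sum of $\|\zeta\|_B^2$ over one large block by a quadratic form in $\zeta$, whose mean is at most $C'$ by \eqref{e:Cj}. So this sum has a small exponential moment. The sums for large blocks that do not touch are independent. We colour the large blocks with $81$ colours so that touching blocks have different colours, and apply H\"older's inequality.

Suppose $H(X)\prec e^{-a+b}$. We have $a(\vp+\zeta)\ge\frac12a(\vp)-a(\zeta)$ and $b(\vp+\zeta)\le2b(\vp)+2b(\zeta)$. Using these, and Cauchy's estimate in the direction $\zeta$, we find for small $g$ that
\begin{equation}\label{e:shift}
|H(\psi+\zeta)|\le\omega(X)\chi(X),\qquad|H(\psi+\zeta)-H(\psi)|\le C'h^{-1}\omega(X)\chi(X).
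\end{equation}
If also $|X|\le81$, then
\begin{equation}\label{e:taylor}
\bigl|H(\psi)-I(X,\psi)\Tay_{<p}(H/I(X))(\psi)\bigr|\le C_p(\|\psi\|_X/h)^p\,\omega(X).
\end{equation}
When $\|\psi\|_X\le h/2$, this is Cauchy's estimate for $H/I(X)$ on the ball of radius $h$, since $\omega(X)\ge1/C$ in that case. Otherwise we bound the two terms on the left separately, using \eqref{e:I}.

\subsection{Construction of $K_+$}

Let $k(X)=K(X)/I(X)$. For connected $X$, define
\[
F(X)+F_4(X)=\Tay_{\le4}\Bigl(k^T(X)-\Xi(X)+\mathbf 1_{|X|=1}\sum_{x\in X}(\nu_j\tau_x+z_j\tau_{\Delta,x})\Bigr),
\]
where $F(X)$ has degree at most $2$ and $F_4(X)$ is quartic. We now have two expansions of $\log Z_j$, one from \eqref{e:K} and \eqref{e:cluster} and one from Lemma~\ref{l:Xi}. Comparing them, we find
\begin{equation}\label{e:zero}
\sum_XF(X)=\mathrm{const},\qquad\sum_XF_4(X)=0 .
\end{equation}
On $\|\xi\|_X<h$, the bounds in \eqref{e:cluster}, Lemma~\ref{l:Xi} and Theorem~\ref{t:bulk}(a), with our choice of $\eta$, give
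\begin{equation}\label{e:F}
|F(X)+F_4(X)-\Tay_{\le4}k(X)|\le C'\eps^2(C/A)^{|X|},\qquad
|F(X)|+|F_4(X)|\le\eps(C/A)^{|X|}.
\end{equation}

Evaluate \eqref{e:K} at $\psi+\zeta$, and write $I(B,\psi+\zeta)=I_+(B,\psi)+\delta(B)$. Multiply by $\prod_X(1+f(X))$, where $f(X)=e^{-F(X,\psi)}-1$. By \eqref{e:zero} this product is a constant.

Expanding all products gives a sum over collections of \emph{pieces} of three kinds: components $X$ carrying $K(X,\psi+\zeta)$, blocks $B$ carrying $\delta(B)$, and connected sets $X$ carrying $f(X)$. Blocks not covered by a piece of the first two kinds carry $I_+(B,\psi)$. Let $K_+(U)$ be the sum of the expectations of the collections whose pieces have closures with union $U$, with the factor $I_+(\Lambda\setminus U)$ removed.

The dependence on $\zeta$ is confined to within distance $r$ of $U$, so $K_+$ factorises over components by \eqref{e:Cj}. It is even and covariant, it has the stated locality, and it represents $\Ex_+\theta Z_j$. It remains to prove the bound in \eqref{e:K}.

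\subsection{Nonlinear terms and large sets}\label{s:nl}

By \eqref{e:I} and \eqref{e:shift}, and since $g_+-g=O(g^2)$, we have $|\delta(B)|\le C'g^{1/4}\omega(B)\chi(B)$. Also $|f|\le|F|e^{|F|}$. Give the three kinds of pieces the respective \emph{sizes}
\[
p(Z)=\eps A^{-|Z|},\qquad C'g^{1/4},\qquad|F(Z,\psi)| .
\]
By \eqref{e:F} and \eqref{e:scale}, the last of these is at most $\eps(C/A)^{|Z|}\fn(\bar Z)$.

For a large constant $\Omega$, let $\sigma=\sum_Z(\Omega A)^{|\bar Z|}p(Z)$, summed over all possible pieces in $U$. Let $\sigma'$ be the part of this sum that comes from $\delta$-blocks and large sets. At most $C^m$ connected sets of $m$ blocks contain a given block. Using $|\bar Z|\le|Z|$, \eqref{e:closure} and $A^2\le\eps^{-1}$, we obtain
\[
\sigma\le C'\eps\,\fn(U),\qquad\sigma'\le C'\eps A^{-1}\fn(U).
\]

By \eqref{e:scale}--\eqref{e:shift}, a collection contributes at most $C^{|U|}\omega(U)e^\sigma\prod_Zp(Z)$. Moreover $\sum_Z|\bar Z|\ge|U|$. Consider the collections that have at least two pieces, or that consist of one $\delta$-block or one large set. Together they contribute at most
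\begin{equation}\label{e:nl}
\Bigl(\frac C{\Omega A}\Bigr)^{|U|}\omega(U)(\sigma^2+\sigma')e^{2\sigma}
\le C'\eps A^{-1}\,A_+^{-|U|}e^{-2a_++b_+/2},
\end{equation}
provided $\Omega$ is large and $g$ is small. We call terms that obey the last bound \emph{negligible}.

\subsection{Contraction on small sets}

What remains of $K_+(U)$ is
\[
\sum_{X\text{ small},\ \bar X=U}\Bigl(I_+(U\setminus X)\,\Ex_+K(X,\psi+\zeta)+I_+(U)f(X)\Bigr).
\]
There are at most $C\lambda^4$ terms, and $|U|\le\min\{16,|X|\}$ in each. By \eqref{e:shift} we may drop $\zeta$, and we may replace $f$ by $-F$, with negligible error.

We apply \eqref{e:taylor} to $K(X)$ with $p=5$. By \eqref{e:scale}, the remainders add up to at most
\begin{equation}\label{e:contr}
C\lambda^{-1}\eps\,A_+^{-|U|}e^{-2a_++b_+/2}.
\end{equation}
In the Taylor polynomial we replace $I(X)$ by $I_+(X)$, and $\Tay_{\le4}k$ by $F+F_4$, again with negligible error. The terms $F$ cancel, and we are left with $I_+(U)\sum_XF_4(X,\psi)$.

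For a block $B$, let $\psi_B$ be the constant field equal to the value of $\psi$ at a corner of $B$. If $B\subset X$ and $X$ is small, then $\|\psi-\psi_B\|_X\le C\lambda^{-2}\|\psi\|_{+,U}$. So, at the cost of another term of the form \eqref{e:contr}, we may replace the sum over $X$ by
\[
\sum_{B\subset U}\ \sum_{X\supset B\text{ small},\ \bar X=U}|X|^{-1}F_4(X,\psi_B).
\]
By \eqref{e:zero} and covariance, the sum of $|X|^{-1}F_4(X)$ over \emph{all} connected $X\supset B$ vanishes on constant fields.

Suppose $B$ is at distance more than $64r$ from the boundary of its large block. Then the inner sum is either empty or runs over all small $X\supset B$. In the latter case $|U|=1$, and the inner sum equals minus the sum over large $X\supset B$, which is negligible by \eqref{e:F}. There are at most $C\lambda^3$ other blocks $B$. Each contributes at most $C\lambda^{-4}\eps A^{-|U|}\fn(U)^2$, which again gives \eqref{e:contr}.

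Altogether,
\[
K_+(U)\prec(C\lambda^{-1}+C'A^{-1})\,\eps\,A_+^{-|U|}e^{-2a_++b_+/2}.
\]
For large $\lambda$ and small $g$, this is \eqref{e:K} at scale $j_+$.

\subsection{Observables}

We make the same expansion of \eqref{e:KS}, with the same $F$. Now $U$ is the union of $Y_{S,+}$ and the closures of the pieces. Each component of $U$ carries the marked points that it contains, so this defines observable coordinates $K_+^S$. They have the stated locality and linearity.

The only new pieces are the marked components. Let $X$ be one of them, with set of marks $S'$, and let $m=|X\setminus Y_{S'}|$. We claim that
\begin{equation}\label{e:m2}
|\bar X\setminus Y_{S',+}|\le m/2 .
\end{equation}
If $|S'|=1$ and $m\le\lambda-2$, the left side is zero. If $|S'|=1$ and $m>\lambda-2$, use \eqref{e:closure} with $|X|\le m+81$. If $|S'|\ge2$, then $m\ge\frac12\rho_0-81k-1$, and \eqref{e:closure} again suffices when $\rho_0$ is large.

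We give $X$ the size $\cN^{S'}A^{-m}$ and the weight $(\Omega A)^{m/2}$. The sum of weight times size over all such $X$ is at most $C_k\cN^{S'}$. The part with $m\ge1$ is at most $C_kA^{-1/2}\cN^{S'}$. By \eqref{e:m2}, the product of the weights in a collection is at least $(\Omega A)^{|U\setminus Y_{S,+}|}$. So the argument of Section~\ref{s:nl} applies, with the unmarked pieces contributing a factor $e^{2\sigma}$, or $\sigma e^{2\sigma}$ if at least one is present.

Let $|S|\ge2$. A collection with a single marked component has $m\ge1$, and all other collections correspond to partitions of $S$ into at least two parts. This proves \eqref{e:step2}.

For one marked point, the same argument bounds the contribution to $\cN_+$ of all collections but one by $C'A^{-1/2}\cN$. The exception consists of the single piece $X=Y$. It has $U=Y_+$, and its value is $I_+(U\setminus Y)\,\Ex_+K^1(Y,\psi+\zeta)$. By \eqref{e:shift}, \eqref{e:taylor} and \eqref{e:scale}, this equals
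\[
I_+(U\setminus Y,\psi)\,I(Y,\psi)\,\Tay_{<p}\bigl(K^1(Y)/I(Y)\bigr)(\psi)
\]
plus a term of norm at most $(C_p\lambda^{-p}+C'h^{-1})\cN$.

The Taylor polynomial depends only on the field in $Y^+$. We may therefore multiply $\psi$ by a smooth cutoff, so that $\|\psi\|_\Lambda\le Ch\,\fn(U)^{1/2}$. By Lemma~\ref{l:ratio}(a), the polynomial is then bounded by
\[
C_p\,\fn(U)^{p/2}\Bigl(\sup_{\|\xi\|_\Lambda<h}|\Tay_{<p}O_j(\xi)|+A^{-1/2}\cN\Bigr).
\]
With \eqref{e:scale}, this gives \eqref{e:step1} and completes the proof of Theorem~\ref{t:step}. \qed

\end{document}
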